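\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=13cm,textheight=21cm,hmarginratio=1:1,vmarginratio=1:1]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\dA}{\mathrm{dA}}
\newcommand{\Ordo}{\mathrm{O}}
\newcommand{\ordo}{\mathrm{o}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\title[Airy statistics and contact points at a hard wall]
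{Airy statistics and contact points for\\ planar Coulomb gases at a hard wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{60B20, 30H20, 35R35}
\keywords{Coulomb gas, hard wall, Ginibre ensemble, Airy kernel,
Tracy--Widom law, obstacle problem}

\begin{document}

\begin{abstract}
We find the local statistics of a planar determinantal Coulomb gas at two
kinds of special points on a hard wall. The potential and the wall are
$C^2$-smooth, and no symmetry is assumed. Where the one-dimensional part of
the equilibrium measure ends with a square root, the gas converges to the
Airy point process on the scale $N^{-2/3}$, with independent exponential
distances to the wall on the scale $N^{-1}$. Where the two-dimensional part
of the droplet detaches from a charged wall, we obtain a one-parameter family
of limiting kernels. Together with a third limit theorem, this answers the
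questions of Byun on the wall statistics of the Ginibre ensemble conditioned
to lie in a half-plane. In particular, for a complex Ginibre matrix
conditioned to be stable, the largest imaginary part of an eigenvalue has
Tracy--Widom fluctuations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}
\subsection{Coulomb gases behind a hard wall}
Let $E$ be the closure of a domain in the complex plane whose boundary
$\Gamma$, the \emph{wall}, is $C^2$-smooth. Let $Q$ be a real-valued
$C^2$-smooth function on $\C$. If $E$ is unbounded, we require that
$Q(z)\ge(2+\epsilon_0)\log|z|$ for large $z\in E$, with $\epsilon_0>0$.
We write $\dA$ for Lebesgue measure and consider $N$ random points in $E$
with the law
\begin{equation}\label{eq:law}
\frac{1}{Z_N}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^N\e^{-NQ(z_j)}\,\dA(z_j).
\end{equation}
Let $\Pol_N$ be the space of polynomials of degree less than $N$, with the
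norm
\[
\|P\|^2=\int_E|P|^2\e^{-NQ}\dA .
\]
We use the same symbol for the norm of other functions on $E$.
If $P_0,\ldots,P_{N-1}$ is an orthonormal basis, the points form a
determinantal process with kernel
\[
K_N(z,w)=\e^{-N(Q(z)+Q(w))/2}\sum_{j=0}^{N-1}P_j(z)\overline{P_j(w)}.
\]

On the macroscopic scale the gas follows the \emph{equilibrium measure} $\mu$
of $Q$ on $E$. This is a probability measure with compact support $S\subset E$,
and for a suitable constant $F_Q$ the function
\[
V(z)=F_Q+2\int\log|z-w|\,\diff\mu(w)
\]
is continuous on $\C$, with $V\le Q$ on $E$ and $V=Q$ on $S$; see
\cite[Chapter~I]{ST}. We put $u=Q-V$ and $S^*=\{z\in E:u(z)=0\}$.

The measure $\mu$ may have both a planar part and a part carried by the wall,
and the second may reach beyond the first. A \emph{contact point} then marks
the place where the planar part leaves the wall, and an \emph{endpoint} marks
the place where the charge on the wall runs out. We study the gas near these
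two kinds of points.

Let $T_N$ be changes of variables with constant Jacobians $J_N$, which take
any compact subset of the open upper half-plane $\Hp$ into $E$ for large $N$.
We say that \emph{the gas has the limiting kernel $K$ under $T_N$} if there
are unimodular functions $c_N$ such that
\[
J_N\,c_N(\zeta)\overline{c_N(\zeta')}\,K_N(T_N\zeta,T_N\zeta')
\longrightarrow K(\zeta,\zeta')
\]
locally uniformly on $\Hp\times\Hp$. All correlation functions of the
rescaled points then converge, and so does the law of the point process.

\subsection{The Airy process at an endpoint}
We call $p\in\Gamma$ a \emph{regular endpoint} if, in a neighborhood of $p$,
the set $S$ is a subarc of $\Gamma$ which ends at $p$, and the density of
$\mu$ at arc length distance $s$ from $p$ is
\begin{equation}\label{eq:sqrt}
\rho(s)=c\,s^{1/2}\big(1+\Ordo(s^\alpha)\big),\qquad s\to0,
\end{equation}
for some $c,\alpha>0$. After an isometry of the plane we may assume that
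$p=0$, that near the origin
\[
E=\{x+\imag y:\ y\ge\gamma(x)\},\qquad \gamma(0)=\gamma'(0)=0,
\]
and that the arc lies in $\{x\le0\}$. We shall see in
Lemma~\ref{lem:expansion} that the slope $m=\partial_yu(0)$ exists and is
necessarily positive. We rescale the two directions differently:
\begin{equation}\label{eq:TN}
T_N(\xi,t)=\ell\xi+\imag\Big(\gamma(\ell\xi)+\frac{t}{mN}\Big),
\qquad \ell=(\pi cN)^{-2/3}.
\end{equation}
The Airy kernel is
$K_{\Ai}(\xi,\xi')=\int_0^\infty\Ai(\xi+s)\Ai(\xi'+s)\,\diff s$.

\begin{thm}[Airy universality at a hard wall]\label{thm:airy}
At a regular endpoint, the gas has the limiting kernel
\[
K_{\Ai}(\xi,\xi')\,\e^{-(t+t')/2}
\]
under the maps \eqref{eq:TN}.
\end{thm}

In the limit, the coordinates $\xi_j$ thus form the Airy point process, and
the coordinates $t_j$ are standard exponential variables, independent of each
other and of the $\xi_j$. Let $F_2(s)=\det(I-K_{\Ai})_{L^2(s,\infty)}$ be the
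Tracy--Widom distribution function \cite{TW}.

\begin{thm}[The last particle]\label{thm:TW}
At a regular endpoint, for every small enough $r_0>0$ and every $s\in\R$,
\[
\lim_{N\to\infty}\mathbb{P}\Big((\pi cN)^{2/3}\max_{|z_j|<r_0}\Re z_j\le s\Big)
=F_2(s).
\]
If the origin is the only point of $S^*$ with $\Re z\ge0$, the same holds
for the maximum over all $j$.
\end{thm}

\begin{rem}
Nothing is assumed about the shape or topology of $S$ away from $p$. The
potential does not depend on $N$, and it need not be subharmonic.
\end{rem}

\subsection{Scaling limits at contact points}\label{ss:contact}
For $q\in\Gamma$, let $e(q)$ be the unit tangent for which $\imag e(q)$ points
into $E$. Suppose that an open arc of $\Gamma$ around $p$ belongs to $S$.
Then $u$ is $C^1$-smooth up to this arc from either side (see
Subsection~\ref{ss:reg}). Let $m_+(q)$ and $m_-(q)$ be its derivatives in the
direction $\imag e(q)$, computed inside and outside $E$, respectively. We have
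$0\le m_+\le m_-$, and the density of $\mu$ on the arc is $(m_--m_+)/(4\pi)$.
We call $p$ a \emph{charged point} if $m_+(p)<m_-(p)$.

Let $p$ be charged, with $\Delta Q(p)>0$, where $\Delta=\partial\bar\partial$.
For $q\in\Gamma$ near $p$, let $\tau(q)$ be the length of the longest segment
in $S^*$ which starts at $q$ and follows the inner normal. We define the
\emph{signed thickness}
\[
\sigma(q)=\tau(q)-\frac{m_+(q)}{4\Delta Q(p)}.
\]
At most one of the two terms is nonzero. The signed thickness is positive where
a planar layer of $S^*$ rests on the wall, and negative where $u$ grows
linearly away from the wall. Contact points occur at the transition.

Let $\Phi$ be the standard normal distribution function. For $\lambda\in\R$
and $\zeta,\zeta'\in\Hp$ we put
\begin{equation}\label{eq:Klambda}
K_\lambda(\zeta,\zeta')=\sqrt{\frac{2}{\pi^3}}\;\e^{-(\Im\zeta)^2-(\Im\zeta')^2}
\int_{-\infty}^{\lambda}
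\frac{\e^{-2t^2-2\imag t(\zeta-\overline{\zeta'})}}{\Phi(2t)}\,\diff t .
\end{equation}

\begin{thm}[Universality at contact points]\label{thm:contact}
Let $p$ be a charged point with $\Delta Q(p)>0$, and put
$\ell=(N\Delta Q(p))^{-1/2}$. Suppose that the points $q_N\in\Gamma$ tend to
$p$ and that $\sigma(q_N)/\ell\to\lambda\in\R$. Then the gas has the limiting
kernel $K_\lambda$ under $T_N\zeta=q_N+\ell e(q_N)\zeta$.
\end{thm}

\begin{rem}
If $\sigma(p)=0$ we may take $q_N=p$, which gives $K_0$. In the example of
Subsection~\ref{ss:ginibre}, every $\lambda$ occurs within a window of order
$N^{-1/2}\log N$ around the contact point. Letting $\lambda\to+\infty$ in
\eqref{eq:Klambda} gives the semi-hard edge kernel of \cite{ACC}. If we first
translate by $\imag\lambda$, we get the error function kernel of a free edge
instead.
\end{rem}

\subsection{Historical remarks}
Armstrong, Serfaty and Zeitouni \cite{ASZ} showed that a Ginibre ensemble
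pushed against a wall places a positive fraction of its charge on the wall.
For a half-plane, Byun \cite{Byun} recently computed the equilibrium measure,
and Bouali \cite{Bouali} extended the computation to the elliptic ensembles.
Byun found that the charged part of the wall overhangs the planar droplet,
and that the droplet meets the wall in two logarithmic cusps. In
\cite[Remark~5]{Byun} he raises three questions. Does the overhang carry
sine kernel statistics? Do its endpoints belong to the Airy class? What are
the scaling limits at the cusps? Theorem~\ref{thm:ginibre} below answers all
three.

The usual hard edge kernel appeared for truncated unitary matrices \cite{ZS},
and was found for radial potentials in \cite{Seo} and \cite{ACC}. The closest
earlier result without symmetry is due to Cronvall and Wennman \cite{CW}. They
prove hard edge universality for real-analytic potentials and analytic Jordan
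walls inside the unconstrained droplet. They also treat regular free edges,
which extends \cite{HW-Acta}, and walls which coincide with the free edge.
Neither endpoints nor contact points occur in these settings. For cusps and
double points of a free droplet, we refer to \cite{AKMW}.

On the real line, Airy universality is classical; see \cite{DKMVZ} and
\cite{LL-edge}. Deformations of the Airy kernel arise in the plane when the
potential varies with $N$ so that the ensemble becomes almost Hermitian
\cite{Bender}. We are not aware of an earlier Airy limit for a planar gas
with a fixed potential.

\subsection{Outline of the main ideas}
Near an endpoint, the weight confines the gas to a layer of width $1/N$. On
this scale a weighted polynomial hardly varies, so its area norm reduces, by
Laplace's method, to a norm on the wall. This reduction, as well as the
$\bar\partial$-correction which turns a cut-off holomorphic function into a
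polynomial, is used for fixed weights by Hedenmalm and Wennman \cite{HW-hard}.

We bound the kernel from both sides by means of its extremal property.
For the upper bound, we show that limits of rescaled polynomials belong to a
Paley--Wiener type space. For the lower bound, we approximate the elements of
that space by polynomials. This two-sided scheme is the one of \cite{CW}, and
has a one-dimensional precursor in the work of Levin and Lubinsky
\cite{LL-edge}.

Two points need care. First, at an endpoint the Bernstein--Walsh inequality
is too weak by a factor $N^{1/3}$. We remove this loss by examining the point
where a suitably weighted polynomial is largest. Second, the geometry at a
contact point may converge only logarithmically, so the
$\bar\partial$-estimate must not lose any power of $N$. We obtain a
scale-invariant estimate by spreading out one unit of the charge on the wall.
(Redistributing the mass of a weight in H\"ormander's estimate is a known
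device, cf.\ \cite{BO}.) All the constructions are then local, and no global
model for the orthogonal polynomials is needed.

\subsection{Notational conventions}
We write $\D(z,r)$ for open disks, $z=x+\imag y$ and $\zeta=\xi+\imag\eta$.
For real $x$ we put $x_\pm=\max(\pm x,0)$. Fractional powers have their
principal values, and we note that $\Re z^{3/2}$ is continuous on $\C$.
The letter $C$ denotes positive constants which do not depend on $N$.
We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$.
Throughout, $N$ is taken sufficiently large.

\section{Extensions and applications}
\subsection{Charged points on the scale \texorpdfstring{$1/N$}{1/N}}
The next result completes the picture along the wall. When $m_+(p)=0$, its
kernel is the hard edge kernel of \cite{ZS,Seo,CW}.

\begin{thm}[Band-limited kernels]\label{thm:band}
At a charged point $p$, the gas has the limiting kernel
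\[
B(\zeta,\zeta')=\frac1\pi\int_{m_+(p)/2}^{m_-(p)/2}
t\,\e^{\imag t(\zeta-\overline{\zeta'})}\,\diff t
\]
under $T_N\zeta=p+e(p)\zeta/N$.
\end{thm}

\begin{rem}\label{rem:sine}
The projection of this process onto the wall is never the sine process.
Indeed, with $I=[m_+(p)/2,m_-(p)/2]$, integrating out the normal coordinates
shows that its two-point function at separation $\xi$ is
\[
\frac{1}{4\pi^2}\int_I\int_I
\Big(1-\frac{4tt'}{(t+t')^2}\cos\big((t-t')\xi\big)\Big)\diff t\,\diff t',
\]
which is positive at $\xi=0$. The two-point function of the sine process is
recovered only in the limit $m_-/m_+\to1$.
\end{rem}

\subsection{The Ginibre ensemble in a half-plane}\label{ss:ginibre}
Take $Q(z)=|z|^2$ and $E=\{\Re z\le a\}$. Then \eqref{eq:law} describes the
eigenvalues of a complex Ginibre matrix, conditioned to lie in $E$. The case
$a=0$ is that of a stable matrix.

Let $-\sqrt2<a<1$. There is a unique $\theta_0\in(0,\pi)$ with
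\[
a=\frac R\pi\big((\pi+\theta_0)\cos\theta_0-\sin\theta_0\big),\qquad
R=\Big(\frac{\pi}{\pi+\theta_0-\sin\theta_0\cos\theta_0}\Big)^{1/2}.
\]
For $0\le\theta\le\pi$ we put
\begin{equation}\label{eq:Y}
\begin{gathered}
Y(\theta)=\frac R\pi\Big((\pi+\theta_0)\sin\theta
+(\cos\theta-\cos\theta_0)L(\theta)\Big),\\
L(\theta)=\log\bigg|\frac{\sin\frac12(\theta+\theta_0)}
{\sin\frac12(\theta-\theta_0)}\bigg|.
\end{gathered}
\end{equation}
We use the following description of the equilibrium measure. It is due to Byun
\cite[Theorem~2.2]{Byun}, and we take it in the form given in
\cite[Theorem~1.1 and Lemmas~4.1--4.6]{Bouali}.

\begin{itemize}
\item[(G1)] On $[0,\theta_0]$, the function $Y$ increases strictly from $0$ to
$b=Y(\theta_*)$ and then decreases strictly to $y_c=Y(\theta_0)$. Moreover,
$Y''(\theta_*)<0$.
\item[(G2)] The set $S$ consists of the segment $[a-\imag b,a+\imag b]$ and the
closed region between the wall and the curves
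$a-R(\cos\theta_0-\cos\theta)\pm\imag Y(\theta)$, $\theta_0\le\theta\le\pi$.
\item[(G3)] The conformal map $Z$ of $\{|w|>1\}$ onto $\C\setminus S$ with
$Z(\infty)=\infty$ and $Z'(\infty)>0$ has the boundary values
$Z(\e^{\pm\imag\theta})=a-R(\cos\theta_0-\cos\theta)_+\pm\imag Y(\theta)$, and
\[
\partial V(Z(w))+Z(w)=2a+R\big(w+w^{-1}-2\cos\theta_0\big).
\]
\end{itemize}
For $0\le y\le b$, let $\theta_1(y)\in[0,\theta_*]$ solve $Y(\theta)=y$. For
$y_c\le y\le b$, let $\theta_2(y)\in[\theta_*,\theta_0]$ solve the same
equation, and put $\theta_2(y)=\theta_0$ for $y<y_c$. By symmetry it is enough
to consider the upper half of the wall.

\begin{thm}[The constrained Ginibre ensemble]\label{thm:ginibre}
Let $-\sqrt2<a<1$.

\noindent{\rm(a)} For $0\le y<b$, Theorem~\ref{thm:band} applies at
$a+\imag y$, with
\[
m_-=4R(\cos\theta_1(y)-\cos\theta_0),\qquad
m_+=4R(\cos\theta_2(y)-\cos\theta_0).
\]

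\noindent{\rm(b)} The point $a+\imag b$ is a regular endpoint, so
Theorems~\ref{thm:airy} and \ref{thm:TW} apply there, with
\[
c=\frac{2R\sin\theta_*}{\pi}\sqrt{\frac{2}{|Y''(\theta_*)|}},\qquad
m=4R(\cos\theta_*-\cos\theta_0).
\]

\noindent{\rm(c)} For every $\lambda\in\R$, the gas has the limiting kernel
$K_\lambda$ under
\[
T_N\zeta=a+\imag\Big(y_c-\frac{\lambda\log N}{2\pi\sqrt N}\Big)
+\frac{\imag\zeta}{\sqrt N}.
\]

\noindent{\rm(d)} If $a\le0$, then $(\pi cN)^{2/3}(\max_j\Im z_j-b)$ converges
in law to $F_2$.
\end{thm}

\begin{rem}\label{rem:semicircle}
For $a\le-\sqrt2$, the measure $\mu$ has the density $\pi^{-1}\sqrt{2-y^2}$ on
the wall \cite{ASZ}. Parts (b) and (d) then hold with $b=\sqrt2$,
$c=2^{3/4}/\pi$ and $m=2|a|$.
\end{rem}

\section{Estimates for weighted polynomials}
\subsection{A global bound}
The following estimate is of Bernstein--Walsh type; compare
\cite[Section~2]{CW}.

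\begin{lem}\label{lem:BW}
For $P\in\Pol_N$ we have $|P|^2\e^{-NV}\le CN^2\|P\|^2$ on $\C$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:onesided}
V(z)\le V(z_0)+C|z-z_0|,\qquad z_0\in S,\quad|z-z_0|\le1 .
\end{equation}
There is an $r>0$ such that each $z_0\in S$ lies on the boundary of a disk
$\D(z_1,r)\subset E$. In this disk,
$|z-z_0|^2\le2\Re[(z-z_0)\overline{(z_1-z_0)}]$. By Taylor's formula for $Q$,
there is therefore an affine function $l$, with $l(z_0)=V(z_0)$ and uniformly
bounded gradient, such that $V\le Q\le l$ in the disk. The function $V-l$ is
subharmonic, and uniformly bounded on $\D(z_1,r+2)$. The maximum principle in
the annulus gives $V-l\le C\log^+(|z-z_1|/r)$ there, and \eqref{eq:onesided}
follows.

Let $P\ne0$. The function $\log|P|^2-NV$ is subharmonic off $S$ and tends to
$-\infty$ at infinity, so it attains its maximum at some $z_0\in S$. By
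\eqref{eq:onesided}, $|P|\le C|P(z_0)|$ on $\D(z_0,1/N)$. Cauchy's estimate
then gives $|P|\ge|P(z_0)|/2$ on a concentric disk of radius $\asymp1/N$.
This disk meets $E$ in a set of area $\gtrsim N^{-2}$, on which
$NQ\le NV(z_0)+C$. Hence $\|P\|^2\gtrsim N^{-2}|P(z_0)|^2\e^{-NV(z_0)}$.
\end{proof}

\subsection{A scale-invariant \texorpdfstring{$\bar\partial$}{dbar}-estimate}
Fix a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ on $\D(0,1)$ and
supported in $\D(0,2)$. Given $q\in\Gamma\cap S$ and a small $r>0$, we put
$\chi_r(z)=\chi((z-q)/r)$. We call the disk $\D(q,r)$ \emph{admissible} if it
contains a subarc of $\Gamma$ of length $r/4$ on which $N\mu$ is at least
$4/r$ times arc length.

\begin{lem}\label{lem:dbar}
If $\D(q,r)$ is admissible and $F$ is entire, there is a $P\in\Pol_N$ with
\[
\int_\C|P-\chi_rF|^2\e^{-NV}\dA\le C\int_{r<|z-q|<2r}|F|^2\e^{-NV}\dA ,
\]
where $C$ does not depend on $N$, $q$, $r$ or $F$.
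\end{lem}

\begin{proof}
Let $\nu$ be normalized arc length on the subarc. Then $\nu\le N\mu$, so
\[
\psi(z)=NV(z)-2\int\log|z-w|\,\diff\nu(w)
\]
is subharmonic on $\C$. Put $W(z)=r^2+|z-q|^2$. Since $\nu$ is a probability
measure on $\D(q,r)$ with $\nu(\D(z,t))\lesssim t/r$ for all $z$ and $t$, we have
$\e^{-\psi}\asymp W\e^{-NV}$.

We apply H\"ormander's estimate \cite[Section~4.2]{Hor} with the weight
$\psi+\log W$, whose Laplacian is at least $r^2/W^2$. It gives a solution of
$\bar\partial v=F\bar\partial\chi_r$ with
\[
\int_\C|v|^2\frac{\e^{-\psi}}{W}\dA\le
\int_\C|F\bar\partial\chi_r|^2\,\frac{W}{r^2}\,\e^{-\psi}\dA .
\]
The left-hand side is comparable to $\int|v|^2\e^{-NV}\dA$. On the right,
$|\bar\partial\chi_r|\lesssim1/r$, and $W\asymp r^2$ on the support of
$\bar\partial\chi_r$. Thus the entire function $P=\chi_rF-v$ satisfies the
stated inequality. Finally, $\int|P|^2\e^{-NV}\dA$ is finite and
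$V=2\log|z|+\Ordo(1)$ at infinity, so $P$ is a polynomial of degree less
than $N$.
\end{proof}

\subsection{A convergence criterion}\label{ss:criterion}
Suppose that we are given points $q_N\in\Gamma\cap S$, scales $\ell\to0$,
numbers $0<J_N\lesssim\ell^2$, and holomorphic polynomials $h_N$. With
$z=q_N+\ell e(q_N)\zeta$, we put
\[
f_P(\zeta)=J_N^{1/2}P(z)\e^{-Nh_N(z)},\qquad P\in\Pol_N,
\]
and
\[
\phi_N(\zeta)=N(V-2\Re h_N)(z),\qquad\psi_N(\zeta)=N(Q-2\Re h_N)(z).
\]
Thus $|f_P|^2\e^{-\phi_N}=J_N|P|^2\e^{-NV}$. Let
$k_N(\zeta,\zeta')=\sum_jf_{P_j}(\zeta)\overline{f_{P_j}(\zeta')}$. Then
\[
k_N(\zeta,\zeta)=\sup\{|f_P(\zeta)|^2:\ P\in\Pol_N,\ \|P\|\le1\},
\]
and, up to unimodular factors of the permitted form,
\begin{equation}\label{eq:Kk}
J_NK_N(z,z')=k_N(\zeta,\zeta')\,\e^{-(\psi_N(\zeta)+\psi_N(\zeta'))/2}.
\end{equation}

\begin{prop}\label{prop:criterion}
Let $\Omega$ be $\C$ or $\Hp$, and let $\calH$ be a Hilbert space of holomorphic
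functions on $\Omega$ with reproducing kernel $k$. Assume that the $\phi_N$ are
uniformly bounded above on compact subsets of $\Omega$, and that the following
two conditions hold.
\begin{itemize}
\item[(U)] Every sequence $f_P$ with $P\in\Pol_N$, $\|P\|\le1$ and $N\to\infty$
has a subsequence which converges locally uniformly on $\Omega$ to an element
of the closed unit ball of $\calH$.
\item[(L)] There is a dense subset of $\calH$, consisting of entire functions,
such that for each $f$ in it and each $\epsilon>0$ one can find
$R_N\ge1/\epsilon$ with the following properties. The disks $\D(q_N,r)$ with
$r=\ell R_N$ are admissible, and the functions
$F(z)=J_N^{-1/2}\e^{Nh_N(z)}f(\zeta)$ satisfy
\[
\limsup_{N\to\infty}\|\chi_rF\|\le\|f\|_\calH,\qquad
\limsup_{N\to\infty}\frac{\ell^2}{J_N}
\int_{R_N<|\zeta|<2R_N}|f|^2\e^{-\phi_N}\dA\le\epsilon .
\]
\end{itemize}
Then $k_N\to k$ locally uniformly on $\Omega\times\Omega$.
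\end{prop}

\begin{proof}
By (U), the functions $k_N(\zeta,\zeta)$ are locally uniformly bounded, and
$\limsup k_N(\zeta,\zeta)\le k(\zeta,\zeta)$.

Take $f$, $\epsilon$ and $F$ as in (L), and let $P$ be given by
Lemma~\ref{lem:dbar}. For large $N$, the integral of $|P-\chi_rF|^2\e^{-NV}$ is
at most $C\epsilon$. As $V\le Q$ on $E$, we obtain
$\limsup\|P\|\le\|f\|_\calH+C\sqrt\epsilon$. As $J_N\lesssim\ell^2$, we also
obtain
\[
\int_{|\zeta|<R_N}|f_P-f|^2\e^{-\phi_N}\dA\le C\epsilon .
\]
For fixed $\zeta\in\Omega$ and small $\epsilon$, the sub-mean value inequality
gives $|f_P(\zeta)-f(\zeta)|\le C_\zeta\sqrt\epsilon$. Letting $\epsilon\to0$,
we find that $\liminf k_N(\zeta,\zeta)\ge|f(\zeta)|^2/\|f\|_\calH^2$. By density,
$\liminf k_N(\zeta,\zeta)\ge k(\zeta,\zeta)$.

The kernels $k_N$ are locally bounded and holomorphic in
$(\zeta,\overline{\zeta'})$, so they form a normal family. Every limit agrees
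with $k$ on the diagonal, and hence everywhere.
\end{proof}

\section{The Airy limit}
In this section the origin is a regular endpoint, normalized as in
Theorem~\ref{thm:airy}. We may assume that $\alpha<\frac12$.

\subsection{The potential near the endpoint}
We put $\kappa=4\pi c/3$.

\begin{lem}\label{lem:expansion}
There are a holomorphic polynomial $h$ of degree at most one and a number $m>0$
such that, as $z\to0$,
\begin{equation}\label{eq:expansion}
\begin{aligned}
V(z)-2\Re h(z)&=-\kappa\Re z^{3/2}+\Ordo(|z|^{3/2+\alpha}),\\
Q(z)-2\Re h(z)&=my+\Ordo(|z|^2).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Parametrize the arc of $S$ by arc length as $g(s)=-s+\Ordo(s^2)$,
$0\le s\le s_0$, with $s_0$ small. Put $\Lambda(z,w)=\log|1-z/w|+\Re(z/w)$.
The rest of $\mu$ has a potential which is harmonic near the origin, and
$\int\rho(s)s^{-1}\diff s<\infty$. Hence, for some $h$ of degree at most one,
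\[
V(z)=2\Re h(z)+2\int_0^{s_0}\Lambda(z,g(s))\rho(s)\,\diff s+\Ordo(|z|^2).
\]
From $\int_0^\infty\big(\frac{1}{z+s}-\frac1s\big)\sqrt s\,\diff s=-\pi\sqrt z$
we obtain by integration
\[
2c\int_0^\infty\Lambda(z,-s)\sqrt s\,\diff s=-\kappa\Re z^{3/2}.
\]

We compare the two integrals. If $s\ge4|z|$ and $w$ lies on the segment from
$-s$ to $g(s)$, then $|\Lambda|\lesssim|z|^2/s^2$ and
$|\nabla_w\Lambda|\lesssim|z|^2/s^3$. In this range, the error term in
\eqref{eq:sqrt} therefore contributes $\Ordo(|z|^{3/2+\alpha})$. Replacing
$g(s)$ by $-s$, and adding the range $s>s_0$, costs $\Ordo(|z|^2)$. If
$s\le4|z|$, then
\[
|\Lambda(z,g(s))|\lesssim\frac{|z|}{s}+\log^+\frac{|z|}{|z-g(s)|},
\]
so the error term in \eqref{eq:sqrt} again contributes
$\Ordo(|z|^{3/2+\alpha})$. In the same range,
\[
|\Lambda(z,g(s))-\Lambda(z,-s)|\lesssim|z|
+\log\Big(1+\frac{C|z|^2}{|z+s|}\Big)+\log\Big(1+\frac{C|z|^2}{|z-g(s)|}\Big),
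\]
and the integral of this against $\sqrt s\,\diff s$ is
$\Ordo(|z|^{5/2}\log\frac1{|z|})$. The first formula follows.

Since $Q(0)=V(0)$, we have $Q-2\Re h=m_0x+my+\Ordo(|z|^2)$ for some real
$m_0,m$. As $u(g(s))=0$, we must have $m_0=0$. Finally, for small $y>0$,
\[
0\le u(\imag y)=my-\frac{\kappa}{\sqrt2}\,y^{3/2}+\Ordo(y^{3/2+\alpha}),
\]
which forces $m>0$.
\end{proof}

We use the notation of Subsection~\ref{ss:criterion} with $q_N=0$, $h_N=h$,
$\ell=(\pi cN)^{-2/3}$ and $J_N=\ell/(mN)$. The number $J_N$ is the Jacobian of
\eqref{eq:TN}. Put
\[
\phi(\zeta)=-\tfrac43\Re\zeta^{3/2},\qquad
\zeta_N(\xi,t)=T_N(\xi,t)/\ell,\qquad\delta=\alpha/4 .
\]
We have $N\kappa\ell^{3/2}=\frac43$. Lemma~\ref{lem:expansion} shows that,
uniformly for $|\zeta|\le2N^\delta$ and $|\zeta_N|\le2N^\delta$, $t\ge0$,
\begin{equation}\label{eq:local}
\begin{gathered}
\phi_N(\zeta)=\phi(\zeta)+\ordo(1),\qquad
\psi_N(\zeta_N(\xi,t))=t+\ordo(1),\\
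\Re\zeta_N=\xi,\qquad|\Im\zeta_N|\lesssim N^{-2/3+2\delta}+tN^{-1/3}.
\end{gathered}
\end{equation}
It follows that
\begin{equation}\label{eq:collapse}
\|P\|^2\ge(1+\ordo(1))\iint_{t\ge0,\ |\zeta_N|\le2N^\delta}
|f_P(\zeta_N(\xi,t))|^2\e^{-t}\,\diff\xi\,\diff t .
\end{equation}

\subsection{An a priori estimate}
Lemma~\ref{lem:BW} gives only
$|f_P|^2\e^{-\phi_N}\lesssim N^{1/3}\|P\|^2$. We now trade the factor $N^{1/3}$
for a power of $|\zeta|$.

\begin{lem}\label{lem:apriori}
With $M=1/\delta$, we have
$|f_P|^2\e^{-\phi_N}\le C(1+|\zeta|)^M\|P\|^2$ on $\C$ for all $P\in\Pol_N$.
\end{lem}

\begin{proof}
Let $\|P\|=1$. Let $\nu_N$ be normalized arc length on the subarc
$\{g(s)/\ell:\ell\le s\le2\ell\}$ of $\ell^{-1}S$, and put
\[
W_N(\zeta)=\exp\Big(M\int\log|\zeta-w|\,\diff\nu_N(w)\Big)\asymp(1+|\zeta|)^M .
\]
The function $G=|f_P|^2\e^{-\phi_N}/W_N$ is continuous and vanishes at infinity,
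and $\log G$ is subharmonic off $\ell^{-1}S$. So $G$ attains its maximum at some
$\zeta_0\in\ell^{-1}S$, and it suffices to bound $G(\zeta_0)$. If
$|\zeta_0|\ge N^\delta$, then $G(\zeta_0)\lesssim N^{1/3-\delta M}\le1$ by
Lemma~\ref{lem:BW}.

Otherwise $\zeta_0=\zeta_N(\xi_0,0)$ with $\xi_0\le0$. Put
$r=(1+|\zeta_0|)^{-1/2}$. Since $\phi(\xi_0)=0$ and
$|\nabla\phi|\le2|\zeta|^{1/2}$, it follows from \eqref{eq:local} that
$|\phi_N|\le C$ on $\D(\zeta_0,r)$. Moreover, $W_N\asymp W_N(\zeta_0)$ there. The
maximality of $G(\zeta_0)$ thus gives $|f_P|\le C|f_P(\zeta_0)|$ on this disk.
By Cauchy's estimate, $|f_P|\ge|f_P(\zeta_0)|/2$ on $\D(\zeta_0,c_1r)$ for a
fixed $c_1>0$. As $r\gtrsim N^{-\delta/2}$, the smaller disk contains
$\zeta_N(\xi,t)$ whenever $|\xi-\xi_0|\le c_1r/2$ and $0\le t\le1$. Now
\eqref{eq:collapse} gives
\[
1\gtrsim r|f_P(\zeta_0)|^2\gtrsim rW_N(\zeta_0)G(\zeta_0)\gtrsim G(\zeta_0).
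\qedhere
\]
\end{proof}

\subsection{The Airy space}
The Airy transform
\[
\calA g(\zeta)=\int_\R g(t)\Ai(\zeta+t)\,\diff t
\]
is a reflection followed by a unimodular Fourier multiplier. It is unitary and
self-adjoint on $L^2(\R)$. The space $\calH_{\Ai}=\calA L^2(0,\infty)$, with the
norm of $L^2(\R)$, consists of entire functions and has the reproducing kernel
$K_{\Ai}(\zeta,\overline{\zeta'})$. A Paley--Wiener theorem for this space is
given in \cite{LL-Airy}. We prove the version that we need.

\begin{lem}\label{lem:airyPW}
{\rm(a)} If $g\in C_c^\infty(0,\infty)$, then
$|\calA g|^2\le C_n(1+|\zeta|)^{-n}\e^{\phi}$ on $\C$ for every $n$.

\noindent{\rm(b)} If $f$ is entire, belongs to $L^2(\R)$, and satisfies
$|f|^2\le C(1+|\zeta|)^M\e^{\phi}$ on $\C$, then $f\in\calH_{\Ai}$.
\end{lem}

\begin{proof}
The classical asymptotics of the Airy function give $|\Ai|^2\le C\e^{\phi}$ on
$\C$. Since $\Re\sqrt{\zeta}\ge0$, the function $t\mapsto\phi(\zeta+t)$ is
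non-increasing. If $A$ is any solution of $A''=\zeta A$ and
$g\in C_c^\infty(\R)$, integration by parts gives
\begin{equation}\label{eq:parts}
\zeta^n\int g(t)A(\zeta+t)\,\diff t
=\int\big((\partial_t^2-t)^ng\big)(t)\,A(\zeta+t)\,\diff t .
\end{equation}
With $A=\Ai$, this proves (a).

For (b), let $\omega=\e^{2\pi\imag/3}$ and
$A_\pm(\zeta)=-\omega^{\mp1}\Ai(\omega^{\mp1}\zeta)$. These functions solve the
Airy equation, and $\Ai=A_++A_-$. In the half-plane $\pm\eta\ge0$ we have
$\phi(\omega^{\mp1}\zeta)=-\phi(\zeta)$, so that $|A_\pm|^2\le C\e^{-\phi}$
there. Take $g\in C_c^\infty(-\infty,0)$ and put
$G_\pm(\zeta)=\int g(t)A_\pm(\zeta+t)\,\diff t$. By \eqref{eq:parts} and the
monotonicity of $\phi$,
\[
|G_\pm|^2\le C_n(1+|\zeta|)^{-n}\e^{-\phi},\qquad\pm\eta\ge0 .
\]
Hence $fG_\pm$ decays faster than any power in the corresponding closed
half-plane, and $\int_\R fG_\pm\,\diff\xi=0$ by Cauchy's theorem. Adding, we
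obtain $\int(\calA f)g=\int f\,\calA g=0$. So $\calA f$ vanishes on
$(-\infty,0)$, and $f=\calA(\calA f)\in\calH_{\Ai}$.
\end{proof}

\subsection{Convergence of the kernel and of the last particle}

\begin{proof}[Proof of Theorem~\ref{thm:airy}]
We apply Proposition~\ref{prop:criterion} with $\Omega=\C$ and
$\calH=\calH_{\Ai}$.

By Lemma~\ref{lem:apriori} and \eqref{eq:local}, the functions $f_P$ with
$\|P\|\le1$ form a normal family, and any limit $f$ satisfies
$|f|^2\le C(1+|\zeta|)^M\e^\phi$. Since $\zeta_N(\xi,t)\to\xi$ and
$\int_0^\infty\e^{-t}\diff t=1$, Fatou's lemma in \eqref{eq:collapse} gives
$\int_\R|f|^2\diff\xi\le1$. Condition (U) now follows from
Lemma~\ref{lem:airyPW}\,(b).

For (L), take $f=\calA g$ with $g\in C_c^\infty(0,\infty)$, and
$R_N=N^\delta$. The disk of radius $r=\ell N^\delta$ is admissible by
\eqref{eq:sqrt}, because $Nr^{3/2}\to\infty$. We have
$\ell^2/J_N\asymp N^{1/3}$, while the integral over the annulus decays faster
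than any power of $N$, by \eqref{eq:local} and Lemma~\ref{lem:airyPW}\,(a).
Next,
\[
\|\chi_rF\|^2\le(1+\ordo(1))\iint_{t\ge0,\ |\zeta_N|\le2N^\delta}
|f(\zeta_N(\xi,t))|^2\e^{-t}\,\diff\xi\,\diff t .
\]
We have $\phi\le0$ on $\R$ and $|\nabla\phi|\lesssim N^{\delta/2}$ on
$\D(0,2N^\delta)$. So \eqref{eq:local} gives $\phi(\zeta_N)\le\ordo(1)(1+t)$ in
the region of integration. By Lemma~\ref{lem:airyPW}\,(a), the integrand is then
at most $C(1+|\xi|)^{-2}\e^{-t/2}$. By dominated convergence the integral tends
to $\int_\R|f|^2\diff\xi$, and (L) holds.

Thus $k_N(\zeta,\zeta')\to K_{\Ai}(\zeta,\overline{\zeta'})$ locally uniformly
on $\C^2$. The theorem follows from \eqref{eq:Kk} and \eqref{eq:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TW}]
For $z\in E\cap\D(0,r_0)$, put $\tilde y=y-\gamma(x)\ge0$. We have
$|\Re z^{3/2}-x_+^{3/2}|\le\frac32|z|^{1/2}|y|$ and $|\gamma(x)|\lesssim x^2$.
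If $r_0$ is small, \eqref{eq:expansion} therefore gives
\[
u(z)\ge\tfrac12m\tilde y+\tfrac12\kappa x_+^{3/2}-Cx_-^{3/2+\alpha}.
\]
Fix $s$, and let $X_N$ be the set of those $(\xi,t)$ with $\xi>s$ and $t>0$ for
which $z=T_N(\xi,t)$ lies in $\D(0,r_0)$. On $X_N$, Lemma~\ref{lem:apriori}
yields
\[
J_NK_N(z,z)=k_N(\zeta_N,\zeta_N)\e^{-\phi_N(\zeta_N)}\e^{-Nu(z)}
\le C_s(1+|\xi|+t)^M\e^{-\frac12t-\frac23\xi_+^{3/2}} .
\]
The right-hand side is integrable over $(s,\infty)\times(0,\infty)$, and the sets
$X_N$ exhaust this quadrant. The probability that $T_N(X_N)$ contains no
particle is
\[
\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{X_N^n}
\det\big[J_NK_N(T_N(\xi_i,t_i),T_N(\xi_j,t_j))\big]_{i,j=1}^n
\prod_{i=1}^n\diff\xi_i\,\diff t_i .
\]
Each determinant lies between zero and the product of its diagonal entries. By
Theorem~\ref{thm:airy} and dominated convergence we may pass to the limit. After
integration in the variables $t_i$, what remains is the Fredholm series for
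$F_2(s)$.

Under the additional hypothesis, compactness and the growth of $Q$ give an
$\epsilon>0$ such that $u\ge\epsilon\log(2+|z|)$ on
$\{z\in E:x\ge-\epsilon,\ |z|\ge r_0\}$. By Lemma~\ref{lem:BW},
$K_N(z,z)\lesssim N^2\e^{-Nu(z)}$. So the expected number of particles in this
set tends to zero, and the second assertion follows.
\end{proof}

\section{Charged points and contact points}
\subsection{Regularity at the wall}\label{ss:reg}
Let $z_0\in S$ be an interior point of $E$. Since $V\le Q$ with equality at
$z_0$, the mean of $V$ over a small circle $\partial\D(z_0,r)$ is at most
$V(z_0)+Cr^2$. By Jensen's formula $\mu(\D(z_0,r/2))\le Cr^2$ for small $r$,
with $C$ independent of $z_0$. Hence $\mu$ has a bounded density in the interior
of $E$, and $\Delta u$ is bounded on bounded subsets of $\C\setminus\Gamma$.

If an open arc of $\Gamma$ belongs to $S$, then $u$ vanishes on it. By the
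boundary $W^{2,n}$-estimates for large $n$ \cite[Chapter~9]{GT}, the function
$u$ is $C^{1,1/2}$-smooth up to the arc from each side. Green's formula then
shows that the density of $\mu$ on the arc is $(m_--m_+)/(4\pi)$. This justifies
the definitions in Subsection~\ref{ss:contact}.

\begin{proof}[Proof of Theorem~\ref{thm:band}]
Take $q_N=p$, $\ell=1/N$ and $J_N=\ell^2$, and let $2\Re h_N$ be the first order
Taylor polynomial of $Q$ at $p$. Write $m_\pm=m_\pm(p)$. Locally uniformly,
$\psi_N\to0$ and $\phi_N\to\phi_*$, where $\phi_*=-m_+\eta$ for $\eta\ge0$ and
$\phi_*=-m_-\eta$ for $\eta\le0$. Let $\calH$ consist of the functions
\[
f(\zeta)=\int_{m_+/2}^{m_-/2}g(t)\e^{\imag t\zeta}\diff t,\qquad
\|f\|^2_\calH=\int_\Hp|f|^2\dA=\pi\int|g(t)|^2\frac{\diff t}{t}<\infty .
\]
Its reproducing kernel is $B$.

By Lemma~\ref{lem:BW}, $|f_P|^2\le C\e^{\phi_N}$ when $\|P\|\le1$. So these
functions form a normal family on $\C$, and any limit $f$ satisfies
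$|f|^2\le C\e^{\phi_*}$ and $\int_\Hp|f|^2\dA\le1$. The Paley--Wiener theorem,
applied on a horizontal line where $f$ is square integrable, shows that
$f\in\calH$. This is (U).

If $g$ is smooth with compact support in $(m_+/2,m_-/2)$, then
$|f|^2\e^{-\phi_*}$ decays faster than any power on $\C$. Since $p$ is charged,
$\D(p,R/N)$ is admissible for large fixed $R$. So (L) holds with $R_N$ equal to
a large constant. We conclude by Proposition~\ref{prop:criterion} and
\eqref{eq:Kk}.
\end{proof}

We also need the following growth estimate. Let
$d(z)=\operatorname{dist}(z,\Gamma)$.

\begin{lem}\label{lem:growth}
Let $p$ be charged. For $q\in\Gamma$ and $z\in E$ close to $p$, we have
$u(z)\le Cd(z)\big(m_+(q)+|z-q|\big)$.
\end{lem}

\begin{proof}
By Kellogg's theorem, we can straighten $\Gamma$ near $p$ by a conformal map
which is a $C^1$-diffeomorphism up to the boundary. This changes distances,
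$\Delta u$ and $m_+$ only by bounded factors, so we may assume that $E$ is the
closed upper half-plane near $p$. Let $r=|z-q|$, and let $v$ be the harmonic
function in $\Hp\cap\D(q,2r)$ with the same boundary values as $u$. Comparison
with multiples of $y(2r-y)$ gives $|u-v|\le Cry$. In particular,
$\partial_yv(q)\le m_+(q)+Cr$. As $v$ is non-negative and vanishes on the
diameter, the Poisson formula for the half-disk gives
$v(z)\le Cy\,\partial_yv(q)$. The lemma follows.
\end{proof}

\subsection{Blow-up of the obstacle problem}
For $\lambda\in\R$ and $\eta\ge0$ we put
\[
U_\lambda(\eta)=2(\eta-\lambda)_+^2-2\lambda_-^2 .
\]
The next lemma is a special case of the classification of global solutions by
Shahgholian and Uraltseva \cite{SU}. We include a short proof.

\begin{lem}\label{lem:global}
Let $U\in C^1(\overline\Hp)$ satisfy $0\le U\le C(1+|\zeta|)^2$, with $U=0$ on
$\R$ and $\Delta U=1_{\{U>0\}}$ in $\Hp$. Then either $U\equiv0$ or
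$U=U_\lambda(\eta)$ for some $\lambda\in\R$.
\end{lem}

\begin{proof}
Scaled gradient estimates give $|\nabla U|\lesssim1+|\zeta|$. Fix $h\in\R$ and
put $D(\zeta)=U(\zeta+h)-U(\zeta)$. Where $D>0$ we have $U(\zeta+h)>0$, and hence
$\Delta D\ge0$. So $D_+$ is subharmonic, and similarly so is $D_-$. Both vanish
on $\R$ and are $\Ordo(1+|\zeta|)$. By the Phragm\'en--Lindel\"of theorem in the
form of Ahlfors and Heins \cite{AH}, the numbers $c_\pm=\sup_\Hp D_\pm/\eta$ are
finite, and $r^{-1}D_\pm(r\zeta)\to c_\pm\eta$ in $L^1_{\mathrm{loc}}(\Hp)$ as
$r\to\infty$. Since $D_+D_-=0$, we have $c_+c_-=0$.

Let $U_\infty\ge0$ be a locally uniform subsequential limit of
$r^{-2}U(r\zeta)$. Then $h\,\partial_\xi U_\infty=(c_+-c_-)\eta$ in the sense of
distributions. As $U_\infty$ is non-negative on entire horizontal lines,
$c_+=c_-$. Hence $c_\pm=0$ and $D\equiv0$. So $U$ depends only on $\eta$. It is
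convex and non-negative, with $U(0)=0$ and $U''=4$ where $U>0$, which leaves
only the stated possibilities.
\end{proof}

For the rest of this section we assume the hypotheses of
Theorem~\ref{thm:contact}. Let $E_N$ be the set $E$ in the variable $\zeta$, let
$d_N$ be the distance to $\partial E_N$, and put $U_N(\zeta)=Nu(T_N\zeta)$. The
curves $\partial E_N$ converge locally to $\R$ in the $C^2$-sense. Since
$m_+(q_N)=\Ordo(\ell)$, Lemma~\ref{lem:growth} gives an $r_0>0$ such that
\begin{equation}\label{eq:UN}
0\le U_N(\zeta)\le Cd_N(\zeta)(1+|\zeta|),\qquad
\zeta\in E_N,\quad|\zeta|\le r_0/\ell .
\end{equation}

\begin{lem}\label{lem:blowup}
We have $U_N\to U_\lambda$ uniformly on bounded parts of $E_N$. On bounded parts
of $\C\setminus E_N$ we have $U_N\le0$, and $U_N(\zeta)\to-\infty$ if $\eta<0$.
\end{lem}

\begin{proof}
The functions $\Delta U_N$ are locally uniformly bounded in the interior of
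$E_N$, and $\Delta U_N=1+\ordo(1)$ where $U_N>0$. By \eqref{eq:UN} and the
boundary estimates, every subsequence has a further subsequence which converges
locally in $C^1$, up to the boundary, to some $U\ge0$. The limit has a bounded
Laplacian, and $\Delta U=1$ on $\{U>0\}$. Since $U\in W^{2,2}_{\mathrm{loc}}$,
we have $\Delta U=0$ almost everywhere on $\{U=0\}$. By Lemma~\ref{lem:global},
$U=U_{\lambda'}$ for some $\lambda'\in(-\infty,+\infty]$, where
$U_{+\infty}=0$.

Suppose that $U_N(\zeta_1)>0$ at a point $\zeta_1\in E_N$ in a fixed bounded
set. The function $U_N-\frac12|\zeta-\zeta_1|^2$ is subharmonic where $U_N>0$. It
is positive at $\zeta_1$, and negative where $U_N=0$, in particular on
$\partial E_N$. By the maximum principle, $U_N\ge r^2/2$ somewhere on
$E_N\cap\partial\D(\zeta_1,r)$, for each fixed $r>0$. It follows that $U_N$
vanishes on the segment $[0,\imag\eta]$ for large $N$ if $0<\eta<\lambda'$. On the
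other hand, $U_N(\imag\eta)>0$ for large $N$ if $\eta>\lambda'_+$. Hence
$\tau(q_N)/\ell\to\lambda'_+$. The $C^1$-convergence gives
\[
\frac{m_+(q_N)}{4\ell\,\Delta Q(p)}=\tfrac14\partial_\eta U_N(0)\to\lambda'_- .
\]
So $\sigma(q_N)/\ell\to\lambda'$, and $\lambda'=\lambda$.

Finally, $m_-(p)>0$, so $u\le-c_1d$ outside $E$ near $p$ for some $c_1>0$. As
$N\ell\to\infty$, the remaining assertions follow.
\end{proof}

We use the notation of Subsection~\ref{ss:criterion} with $J_N=\ell^2$. By
Taylor's formula and the identity $|\zeta|^2=2\eta^2+\Re\zeta^2$, we can choose
holomorphic quadratic polynomials $h_N$ so that
\begin{equation}\label{eq:psi}
\psi_N\to2\eta^2\quad\text{locally uniformly on }\C .
\end{equation}
We have $\phi_N=\psi_N-U_N$, and
\begin{equation}\label{eq:linear}
2\eta^2-U_\lambda(\eta)=4\lambda\eta+\Ordo(1),\qquad\eta\ge0 .
\end{equation}

\subsection{Identification of the limit}

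\begin{lem}\label{lem:apriori2}
Let $P\in\Pol_N$ with $\|P\|\le1$. Then
$|f_P|^2\e^{-\phi_N}\le C(1+|\zeta|)^2$ on the set
\[
\Omega_N=\big\{\zeta\in E_N:\ |\zeta|<r_0/\ell,\ \
d_N(\zeta)>(1+|\zeta|)^{-1}\big\}.
\]
\end{lem}

\begin{proof}
If $\zeta\in\overline{\Omega}_N$, the disk about $\zeta$ of radius
$(1+|\zeta|)^{-1}$ lies in $E_N$. On this disk, $\psi_N$ differs from a harmonic
function by $\Ordo(1)$. The sub-mean value inequality gives
$|f_P|^2\e^{-\psi_N}\lesssim(1+|\zeta|)^2$ at $\zeta$, that is,
\[
|f_P|^2\e^{-\phi_N}\lesssim(1+|\zeta|)^2\e^{U_N}.
\]
This is the desired bound at the points of $T_N^{-1}S$, where $U_N=0$. It is also
the desired bound where $d_N=(1+|\zeta|)^{-1}$, since $U_N\le C$ there by
\eqref{eq:UN}. Where $|\zeta|=r_0/\ell$, Lemma~\ref{lem:BW} gives
$|f_P|^2\e^{-\phi_N}\lesssim\ell^2N^2\lesssim|\zeta|^2$.

On $\overline\Omega_N$ we have $|\zeta+\imag|\asymp1+|\zeta|$. The function
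$\log(|f_P|^2\e^{-\phi_N}|\zeta+\imag|^{-2})$ is subharmonic on
$\Omega_N\setminus T_N^{-1}S$, and we have bounded it on the boundary of this
set. The maximum principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Let $f$ be holomorphic on $\Hp$ with $\int_\Hp|f|^2\e^{-2\eta^2}\dA<\infty$. By
the sub-mean value inequality, its $L^2$-norms on horizontal lines are locally
bounded in $\eta>0$. The Paley--Wiener theorem for strips then gives
$f(\zeta)=\int_\R g(t)\e^{-2\imag t\zeta}\diff t$, with a single function $g$,
and Plancherel's formula gives
\[
\int_\Hp|f|^2\e^{-2\eta^2}\dA=\pi\int_\R|g(t)|^2I(t)\,\diff t,\qquad
I(t)=\int_0^\infty\e^{4t\eta-2\eta^2}\diff\eta .
\]
Here $I(t)=\sqrt{\pi/2}\;\e^{2t^2}\Phi(2t)$. Let $\calH_\lambda$ be the subspace
on which $g$ vanishes for $t>\lambda$. Its reproducing kernel is
\[
k(\zeta,\zeta')=\frac1\pi\int_{-\infty}^\lambda
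\e^{-2\imag t(\zeta-\overline{\zeta'})}\frac{\diff t}{I(t)}
=\e^{(\Im\zeta)^2+(\Im\zeta')^2}K_\lambda(\zeta,\zeta').
\]
By \eqref{eq:Kk} and \eqref{eq:psi}, it suffices to check the conditions of
Proposition~\ref{prop:criterion} with $\Omega=\Hp$ and $\calH=\calH_\lambda$. The
functions $\phi_N$ are locally bounded on $\Hp$ by Lemma~\ref{lem:blowup}.

If $\|P\|\le1$, then $\int_{E_N}|f_P|^2\e^{-\psi_N}\dA\le1$. So the $f_P$ form a
normal family on $\Hp$, and any limit $f$ satisfies
$\int_\Hp|f|^2\e^{-2\eta^2}\dA\le1$. By Lemmas~\ref{lem:blowup} and
\ref{lem:apriori2} and by \eqref{eq:linear}, the function
$G=\e^{2\imag\lambda\zeta}f$ is $\Ordo(1+|\zeta|)$ for $\eta\ge2$. It is also
square integrable on the line $\eta=2$. For $\epsilon>0$, the function
$G/(1-\imag\epsilon\zeta)^2$ belongs to the Hardy space $H^2$ of $\{\eta>2\}$,
and its boundary values converge to those of $G$ in $L^2$ as $\epsilon\to0$.
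Hence the boundary values of $G$ have non-negative spectrum, which means that
$g(t)=0$ for $t>\lambda$. This proves (U).

For (L), take $g\in C_c^\infty(-\infty,\lambda)$. Then $f$ is entire, and
$|f|^2\le C_n(1+|\zeta|)^{-n}\e^{4\lambda\eta}$ for $\eta\ge0$ and all $n$. Let
$R_N=R$ be a large constant. The disks $\D(q_N,\ell R)$ are admissible, because
$p$ is charged and $N\ell\to\infty$. By \eqref{eq:psi},
$\limsup\|\chi_rF\|\le\|f\|_{\calH_\lambda}$. By Lemma~\ref{lem:blowup}, the
functions $\e^{-\phi_N}$ are uniformly bounded on the annulus $R<|\zeta|<2R$ and
tend to zero on its lower half. Using \eqref{eq:linear} on the upper half, we get
\[
\limsup_{N\to\infty}\int_{R<|\zeta|<2R}|f|^2\e^{-\phi_N}\dA\le C_nR^{2-n}.
\]
For $n=3$ and large $R$, this is less than any prescribed $\epsilon$.
\end{proof}

\section{The constrained Ginibre ensemble}
\subsection{Verification of the hypotheses}
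We begin with two consequences of (G3). For $z=Z(w)$ we have
\begin{equation}\label{eq:grad}
\partial_xu=2\Re(\bar z-\partial V),\qquad
\partial_yu=2\Im(z+\partial V)=2R\Im(w+w^{-1}).
\end{equation}
The map $Z$ is symmetric and preserves the upper half-plane, so
$\partial_yu>0$ at all points $z\notin S$ with $y>0$. At a point of
$S^*\setminus S$ we would have $\partial_yu=0$, since $u\ge0$ on the vertical line
through that point. Hence
\begin{equation}\label{eq:Sstar}
S^*\cap\Hp=S\cap\Hp .
\end{equation}
Moreover, at the boundary point $Z(\e^{\imag\theta})$ with
$0\le\theta\le\theta_0$, the derivative along the inner normal of $E$ is
\begin{equation}\label{eq:slope}
-\partial_xu=4R(\cos\theta-\cos\theta_0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ginibre}]
(a) For $y_c<y<b$, the two sides of the wall at $a+\imag y$ correspond to
$\theta_1(y)$ and $\theta_2(y)$. As $m_+\le m_-$, the formulas follow from
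\eqref{eq:slope}. For $0\le y<y_c$, the outer side corresponds to $\theta_1(y)$,
while $u$ vanishes on the inner side. The case $y=y_c$ follows by continuity. In
all cases $\theta_1<\theta_2$, so the point is charged.

(b) By (G2), the set $S$ is a segment of the wall near $a+\imag b$. By (a), the
density at $y=b-s$ is $\frac R\pi(\cos\theta_1-\cos\theta_2)$. By (G1),
\[
\theta_{1,2}=\theta_*\mp\sqrt{2s/|Y''(\theta_*)|}+\Ordo(s).
\]
This gives \eqref{eq:sqrt} with $\alpha=\frac12$ and the stated value of $c$. The
value of $m$ is given by \eqref{eq:slope} with $\theta=\theta_*$.

(c) Differentiation of \eqref{eq:Y} shows that $Y'(\theta)\to-\infty$ as
$\theta\to\theta_0$. So each $y$ near $y_c$ equals $Y(\theta)$ for a unique
$\theta$ near $\theta_0$. We claim that
\[
\sigma(a+\imag y)=R(\cos\theta_0-\cos\theta).
\]
For $y\ge y_c$ this follows from (a), since $\Delta Q=1$. For $y<y_c$ it follows
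from (G2) and \eqref{eq:Sstar}. Since
$L(\theta)=\log(1/|\sigma|)+\Ordo(1)$, formula \eqref{eq:Y} now gives
\[
y_c-y=\frac\sigma\pi\Big(\log\frac1{|\sigma|}+\Ordo(1)\Big),
\]
in agreement with the cusp asymptotics in \cite{Byun}. If
$y_c-y=\lambda\log N/(2\pi\sqrt N)$, then $\sqrt N\sigma\to\lambda$. We have
$e(q)=\imag$ along the wall, and Theorem~\ref{thm:contact} applies.

(d) By Theorem~\ref{thm:TW} and \eqref{eq:Sstar}, it suffices to show that
$Y(\theta)<b$ for $\theta_0\le\theta\le\pi$. As $L\ge0$, we have
$Y(\theta)\le R(1+\theta_0/\pi)\sin\theta$ in this range. If
$\theta_0\ge\pi/2$, this is at most $y_c$, which is less than $b$.

Suppose that $\theta_0<\pi/2$. The condition $a\le0$ reads
$\tan\theta_0-\theta_0\ge\pi$, so $\theta_0>1.35$. At
$\theta=\theta_0-\frac18$ we then have $\sin\theta>0.94$, and consequently
\[
(\cos\theta-\cos\theta_0)L(\theta)>\tfrac{0.94}{8}\log(16\cdot0.94)>0.31,
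\qquad(\pi+\theta_0)(1-\sin\theta)<0.29 .
\]
By \eqref{eq:Y}, $b\ge Y(\theta_0-\frac18)>R(1+\theta_0/\pi)$, and the assertion
follows.
\end{proof}

It remains to justify Remark~\ref{rem:semicircle}. For $a\le-\sqrt2$, the
semicircle density gives \eqref{eq:sqrt} with $c=2^{3/4}/\pi$, and
\[
z+\partial V=a+\sqrt{(z-a)^2+2},
\]
where the root behaves like $z-a$ at infinity. The expressions for
$\partial_xu$ and $\partial_yu$ in terms of $\partial V$ in \eqref{eq:grad} then
give $m=2|a|$ and \eqref{eq:Sstar}. So Theorems~\ref{thm:airy} and \ref{thm:TW}
apply as before.

\end{document}
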